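\documentclass[10pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\PP}{\mathcal{P}}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Geometry of measures with density in Carnot groups:\\ flat tangents in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

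\paragraph*{Abstract}
We prove that every Carnot group, and more generally every graded group, carries a homogeneous distance for which measures with density have flat tangents in all dimensions. The distance is a root of a polynomial, and almost every polynomial in a suitable open set works. As a consequence, the measures with a unique flat tangent are characterised by the existence of their densities with respect to finitely many fixed distances.

\section{Introduction}

The mass that a measure gives to small Euclidean balls already determines its local geometry:

\begin{theorem}[Preiss, \cite{Preiss}]\label{T:preiss}
Let $\alpha>0$ and let $\phi$ be a non-zero Radon measure on $\R^n$ such that
\begin{equation}\label{density}
0<\Theta^\alpha(\phi,x):=\lim_{r\to0}\frac{\phi(B_r(x))}{r^\alpha}<\infty\qquad\text{for $\phi$-almost every $x$.}
\end{equation}
Then $\alpha$ is an integer, almost everywhere the tangents of $\phi$ are multiples of the Lebesgue measures of $\alpha$-planes, and $\phi$ is rectifiable.
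\end{theorem}

The integrality of $\alpha$ is due to Marstrand, and the passage from flat tangents to rectifiability to Marstrand and Mattila; see \cite{DeLellis}. The flatness of tangents is the core of the theorem. Its proofs, including the recent one in \cite{Pigati}, use the scalar product in an essential way.

Little is known for other balls. For norms on $\R^n$ we mention Lorent's work on cubes in $\R^3$ \cite{Lorent}, and the integrality of $\alpha$ for all norms in the plane, due to Del Nin and Merlo \cite{DelNinMerlo}. In the Heisenberg groups $\HH^n$ with the Kor\'anyi norm, Chousionis and Tyson \cite{CT} showed that $\alpha$ is an integer, and Chousionis, Magnani and Tyson \cite{CMT} began the classification of uniform measures in $\HH^1$. Merlo \cite{Merlo1} then proved that measures with $(2n+1)$-density in $\HH^n$ have flat tangents, and he deduced their rectifiability in \cite{Merlo2}. Codimension one in the parabolic space was treated by Merlo, Mourgoglou and Puliatti \cite{MMP}. These flatness results rest on explicit computations with one particular norm, and they concern either codimension one or the group $\HH^1$. We know of no earlier result in the intermediate dimensions of $\HH^n$, $n\geq2$, nor of one for $\alpha>1$ in groups of step at least three.

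In the introduction of \cite{Merlo1} it is suggested that densities should detect measures with a unique flat tangent in every Carnot group and in every codimension. Some care in the choice of the distance is needed. Take $\R^2$ with the dilations $(\lambda x,\lambda^2t)$ and the norm $\max\{|x|,|t|^{1/2}\}$. If $|f(t)-f(t')|\leq|t-t'|^{1/2}$, then the measure $dt$ on the graph $x=f(t)$ has constant $2$-density, and for a function of Weierstrass type none of its tangents is flat; compare \cite{MMP}. Our main result is that a good distance always exists.

\begin{theorem}\label{main}
Every graded group $\G$, and in particular every Carnot group, has a polynomial norm with the following property. If $\alpha>0$ and $\phi$ is a non-zero Radon measure satisfying \eqref{density} for the balls of this norm, then $\alpha$ is an integer and
$$\Tan_\alpha(\phi,x)\subseteq\Theta^\alpha(\phi,x)\,\M(\alpha)\qquad\text{for $\phi$-almost every }x\in\G.$$
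Here $\M(\alpha)$ is the set of the Haar measures of $\alpha$-dimensional homogeneous subgroups that give mass $1$ to the unit ball.
\end{theorem}

A polynomial norm is a homogeneous norm which satisfies the triangle inequality and is a root of a polynomial, as the Kor\'anyi norm is. One and the same norm works for all $\alpha$. With finitely many norms, the tangent is also unique:

\begin{theorem}\label{main2}
On every graded group $\G$ there are finitely many polynomial norms such that, for every $\alpha>0$ and every Radon measure $\phi$, the following are equivalent:
\begin{itemize}
\item[(i)] \eqref{density} holds for each of these norms;
\item[(ii)] for $\phi$-almost every $x$, the blowups of $\phi$ at $x$, normalised by $r^{-\alpha}$, converge as $r\to0$ to a Haar measure of an $\alpha$-dimensional homogeneous subgroup.
\end{itemize}
\end{theorem}

In Carnot groups, (ii) describes the $\mathcal P_\alpha$-rectifiable measures of Antonelli and Merlo \cite{AM1}. So Theorem \ref{main2} characterises them by densities alone, in every group and every dimension. Where a Marstrand--Mattila criterion is available, a single norm is enough:

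\begin{corollary}\label{cor}
Let $\G$ be a Carnot group of Hausdorff dimension $Q$, endowed with the norm of Theorem \ref{main}. A measure with $(Q-1)$-density is absolutely continuous with respect to $\mathcal H^{Q-1}$ and is carried by countably many $C^1_\G$-hypersurfaces. A measure with $1$-density is $\mathcal P_1$-rectifiable.
\end{corollary}

Two limitations should be stated. Our norms are obtained by a genericity argument, so we make no claim about a prescribed norm such as Kor\'anyi's. Also, for general $\alpha$ we do not claim that a single norm forces the tangent to be unique.

We now describe the proof. As in \cite{Preiss} and \cite{Merlo1}, it suffices to show that a uniform measure which is almost flat at infinity is flat. Those papers do this by computing with a quadric that contains the support. We compute no such equation. Instead we single out two conditions on the norm, stated in Definition \ref{nondeg}. Condition (N1) says that the first Taylor coefficients of the Gaussian transform of a flat measure have no spurious \emph{complex} zeros. Condition (N2) says that non-flat uniform measures do not contain open pieces of algebraic sets of low degree. A norm satisfying both is called \emph{nondegenerate}. In Section \ref{S:generic} we prove:

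\begin{theorem}\label{T:generic}
Let $U$ be a polynomial norm on a graded group with $s$ layers, whose degree $\kappa$ is a multiple of $4\,s!$. For every sufficiently large $l\in\N$ there is a neighbourhood $\mathcal O$ of $U^l$ in the space $\PP_{\kappa l}$ such that, with the exception of a Lebesgue null set, all polynomial norms in $\mathcal O$ are nondegenerate.
\end{theorem}

The point is that the degree bound in (N1) does not depend on $l$. The algebraic sets to be excluded in (N2) therefore form a fixed finite-dimensional family, while the space of norms can be made as large as we wish. In Appendix \ref{appendix} we construct a norm $U$ for which all the elements of $\PP_{\kappa l}$ near $U^l$ are norms, so Theorem \ref{T:generic} is not vacuous.

Condition (N1) forces an almost flat uniform measure to lie in an algebraic set of bounded degree and of the expected dimension. This does not yet allow us to use (N2). A slightly tilted sheet of that set may have larger Hausdorff dimension than the measure, and the support could be a thin subset of it. The next result, proved in Section \ref{S:tilted}, rules out the model case of this behaviour for every polynomial norm. We write $\U(m)$ for the set of $m$-uniform measures.

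\begin{theorem}\label{T:tilted}
Let $H_1,\dots,H_L$ be connected subgroups which are not homogeneous and whose limits at infinity have dimension $m$. For any polynomial norm, no measure in $\U(m)$ is supported on a union $a_1H_1\cup\dots\cup a_LH_L$.
\end{theorem}

In Section \ref{S:algebraic} a blowup at a well chosen point and scale reduces the general case to this one, and we obtain:

\begin{theorem}\label{T:rigid}
For a nondegenerate polynomial norm and any $m$ there is an $\varepsilon>0$ such that a measure $\mu\in\U(m)$ is flat as soon as one of its tangents at infinity has distance at most $\varepsilon$ from $\M(m)$.
\end{theorem}

Theorem \ref{main} follows in Section \ref{S:end} by Preiss's connectedness argument. We also borrow from \cite{Preiss} the idea of extracting polynomial equations from expansions at large radii, and from Kirchheim and Preiss \cite{KP} the analyticity of supports.

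\section*{Notation}

\begin{tabular}{ll}
$\delta_\lambda$ & dilations of $\G$\\
$m(V)$ & homogeneous dimension of the graded subspace $V$\\
$T^0$, $T^\infty$ & limits of the subspace $T$ at small and at large scales\\
$\PP_D$ & the space of polynomials containing the polynomial norms of degree $D$\\
$\mu^{x,r}$ & normalised blowup of $\mu$ at the point $x$ and the scale $r$\\
$\U(\alpha)$, $\M(m)$ & uniform measures, flat measures\\
$\lambda_V$ & Haar measure of $V$ with mass $1$ on the unit ball\\
$F^\mu_r$, $F^\mu$ & Gaussian transforms of $\mu$\\
$f^V_j$ & homogeneous Taylor components of $F^{\lambda_V}$
\end{tabular}

\medskip
The degree of a polynomial on $\G$ is always its weighted degree. We write $\dim$ for the topological dimension. Limits of closed sets are Kuratowski limits. For semialgebraic geometry we refer to \cite{BCR}.

\section{Preliminaries}

\subsection{Graded groups and polynomial norms}

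A \emph{graded group} is a simply connected Lie group $\G$ whose Lie algebra splits as $\g=\g_1\oplus\dots\oplus\g_s$ with $[\g_i,\g_j]\subseteq\g_{i+j}$. It is a \emph{Carnot group} if $\g_1$ generates $\g$. We put $n:=\dim\g$ and identify $\G$ with $\g$ by the exponential map. Then $x^{-1}=-x$, connected subgroups are subalgebras, and their Haar measures are Lebesgue measures. The dilations are $\delta_\lambda x=(\lambda x_1,\dots,\lambda^sx_s)$. We write $x':=(x_2,\dots,x_s)$ and fix a scalar product for which the layers are orthogonal. The coordinates of $\g_j$ have degree $j$, and left translations do not raise the degree of a polynomial.

A subspace $V$ is \emph{graded} if it is invariant under dilations, and then $m(V):=\sum_jj\dim(V\cap\g_j)$. Homogeneous subgroups are the graded subalgebras, and $m(V)$ is their Hausdorff dimension. For any subspace $T$ the limits
$$T^0:=\lim_{R\to\infty}\delta_RT,\qquad T^\infty:=\lim_{R\to\infty}\delta_{1/R}T$$
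exist and are graded. They are spanned by the components of highest and of lowest weight of a multivector spanning $T$. Hence $m(T^0)\geq m(T^\infty)$, with equality only if $T$ is graded.

Let $\PP_D$ be the space of even polynomials $q$, homogeneous of degree $D$, such that at the points of $\g_1$ the differential of $q$ vanishes on $\g_2\oplus\dots\oplus\g_s$. Note that $\PP_D\PP_{D'}\subseteq\PP_{D+D'}$.

\begin{definition}
A \emph{polynomial norm} is a $P\in\PP_D$, positive outside $0$, such that $\|x\|:=P(x)^{1/D}$ satisfies $\|xy\|\leq\|x\|+\|y\|$. Its distance is $\|x^{-1}y\|$ and its closed balls are denoted by $B_r(x)$.
\end{definition}

The condition on the differential is no restriction. It follows by differentiating the triangle inequality at the pairs $(e,e)$, $e\in\g_1$, where equality holds. The powers of a polynomial norm are polynomial norms with the same balls.

\subsection{Measures with density and their blowups}

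Fix a polynomial norm $P$ of degree $D$ and a metric inducing the weak convergence of Radon measures. When $\alpha$ is understood we put $\mu^{x,r}(A):=r^{-\alpha}\mu(x\,\delta_rA)$. The set $\Tan_\alpha(\phi,x)$ consists of the limits of $\phi^{x,r_i}$ with $r_i\to0$. The \emph{tangents at infinity} of $\mu$ are the limits of $\mu^{0,R_i}$ with $R_i\to\infty$.

A measure $\mu$ belongs to $\U(\alpha)$ if $0\in\supp\mu$ and $\mu(B_r(x))=r^\alpha$ for all $x\in\supp\mu$ and $r>0$. Such a measure satisfies
\begin{equation}\label{growth}
\mu(B_r(x))\leq(2r)^\alpha\qquad\text{for all }x\in\G\text{ and }r>0 .
\end{equation}
The set $\U(\alpha)$ is compact, and along a convergent sequence in $\U(\alpha)$ the supports converge to the support of the limit. The \emph{flat} measures $\lambda_V$, where $V$ is a homogeneous subgroup with $m(V)=m$, form a compact subset $\M(m)$ of $\U(m)$.

\begin{proposition}\label{tangents}
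If $\phi$ satisfies \eqref{density}, then for $\phi$-almost every $x$ the set $\Tan_\alpha(\phi,x)$ is non-empty, closed and contained in $\Theta^\alpha(\phi,x)\U(\alpha)$. Moreover, together with $\nu$ it contains $\nu^{y,r}$ for all $y\in\supp\nu$ and $r>0$.
\end{proposition}

This is standard. The proof of \cite[Proposition 3.4]{DeLellis} applies to any homogeneous distance, and the last assertion is proved for metric groups in \cite{Mattila}; see also \cite[Section 2]{Merlo1}.

\subsection{Equiregular submanifolds}\label{SS:equi}

Let $Y$ be a connected analytic submanifold of dimension $d$, and let $T_y\subseteq\g$ be its tangent space at $y$, translated to the origin. We call $Y$ \emph{equiregular} if $\dim(T_y\cap(\g_1\oplus\dots\oplus\g_j))$ is independent of $y$ for each $j$. We then write $V_y:=T_y^0$ and $m:=m(V_y)$. The following blowup lemma is essentially due to Magnani and Vittone \cite{MV}.

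\begin{lemma}\label{blowup}
If $Y$ is equiregular, then $V_y$ is a homogeneous subgroup. Near the origin, $y^{-1}Y$ is the graph $\{v+\psi(v)\}$ of an analytic map $\psi\colon V_y\to V_y^\perp$ such that
\begin{equation}\label{psi}
\psi^r(v):=\delta_{1/r}\psi(\delta_rv)=\sum_{k\geq1}r^k\psi_k(v).
\end{equation}
The $j$-th layer of $\psi_k$ is a homogeneous polynomial of degree $j+k$.
\end{lemma}

\begin{proof}
Choose a smooth local frame $Z_1,\dots,Z_d$ of $TY$ such that, in the left trivialisation, $Z_i$ takes values in $\g_1\oplus\dots\oplus\g_{w_i}$, and the components $Z_i^0\in\g_{w_i}$ of the vectors $Z_i(y)$ form a basis of $V_y$. Extend the fields to $\G$, keeping the first property. The push-forwards $Z_i^r$ of $r^{w_i}Z_i$ under $x\mapsto\delta_{1/r}(y^{-1}x)$ depend smoothly on $(r,y)$ up to $r=0$, where they become the left invariant fields $Z_i^0$. Their brackets at the origin lie in $\delta_{1/r}T_y$, so $V_y$ is a subalgebra.

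The time-one flows of $\sum_i u_iZ_i^r$ from the origin parametrise pieces of $\delta_{1/r}(y^{-1}Y)$. They converge smoothly to $\sum_i u_iZ_i^0$, locally uniformly in $u$ and $y$. Since $T_y$ is a graph over $V_y$, the map $\psi$ exists, and we have just shown that $\psi^r\to0$. This gives \eqref{psi}.
\end{proof}

Suppose that $0\in Y$. Put $V:=V_0$ and fix an orthonormal basis $e_1,\dots,e_d$ of $V$ adapted to the layers. Translate to the origin the partial derivatives of $v\mapsto v+\psi(v)$ and take their exterior product. By equiregularity it has no component of weight larger than $m$. Its component of weight $m$ spans $V_{v+\psi(v)}$ and can be written as
\begin{equation}\label{omega}
a(v)\,(e_1+\beta(v)e_1)\wedge\dots\wedge(e_d+\beta(v)e_d).
\end{equation}
Here $a(0)=1$, $\beta(0)=0$, and $\beta(v)\colon V\to V^\perp$ is a linear map preserving the layers.

Let $\sigma$ be the image on $Y$ of the Lebesgue measure of $V$, and let $y=v+\psi(v)$. The blowups $\sigma^{y,r}$, normalised by $r^{-m}$, converge locally uniformly in $y$ to the Haar measure of $V_y$ which gives mass $1$ to the parallelepiped \eqref{omega}. In particular
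\begin{equation}\label{rho}
\lim_{r\to0}\frac{r^m}{\sigma(B_r(y))}=\varrho_P(v):=\frac{a(v)}{|\{w\in V:P(w+\beta(v)w)\leq1\}|}.
\end{equation}

\subsection{Basic properties of uniform measures}

For a measure $\mu$ satisfying \eqref{growth} we define
$$F^\mu_r(x):=r^{-\alpha}\int e^{-P(x^{-1}y)/r^D}d\mu(y),\qquad F^\mu:=F^\mu_1,$$
so that $F_r^\mu(xh)=F^{\mu^{x,r}}(\delta_{1/r}h)$. When $x$ ranges in a compact subset of $\g\otimes\C$, we have $P(x^{-1}y)=P(y)+O((1+\|y\|)^{D-1})$. Hence $F^\mu$ is an entire function, it is bounded on compact sets independently of $\mu$, and it depends continuously on $\mu$.

If $\mu\in\U(\alpha)$, then $F_r^\mu=c_\alpha:=\Gamma(1+\alpha/D)$ on $\supp\mu$. Outside $\supp\mu$ we have $F_r^\mu\to0$ as $r\to0$. Therefore, as in \cite{KP,CT},
\begin{equation}\label{analytic}
\supp\mu=\{x:F_r^\mu(x)=c_\alpha\text{ for all }r>0\}
\end{equation}
is an analytic set. We call $x\in\supp\mu$ \emph{regular} if $\supp\mu$ is an equiregular analytic submanifold near $x$. Regular points are dense in $\supp\mu$, because the smooth points of an analytic set are dense in it.

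\begin{proposition}\label{regular}
Let $\mu\in\U(\alpha)$, let $x$ be a regular point, and use the notation of Subsection \ref{SS:equi} for $x^{-1}\supp\mu$. Then $\alpha=m$, and near the origin $\mu^{x,1}=\varrho_P\,\sigma$. Moreover $\mu^{x,r}\to\lambda_V$ as $r\to0$.
\end{proposition}

\begin{proof}
Near the origin, small balls centred on the support have $\sigma$-measure comparable to $r^m$ and $\mu^{x,1}$-measure $r^\alpha$. A covering argument shows that $\alpha=m$ and that the two measures are comparable. The differentiation theorem for doubling measures and \eqref{rho} give the density, and Lemma \ref{blowup} gives the limit.
\end{proof}

\begin{lemma}\label{flatpiece}
Let $\mu\in\U(m)$ and let $V$ be a homogeneous subgroup with $m(V)=m$. If $\mu(aV)>0$ for some $a\in\G$, then $\mu=\lambda_V$.
\end{lemma}

\begin{proof}
By \eqref{growth}, $aV\cap\supp\mu$ has positive Haar measure in $aV$. By \eqref{analytic} it follows that $aV\subseteq\supp\mu$. A covering argument then shows that $\mu\llcorner aV$ is comparable to the Haar measure. Its $m$-density is $1$ almost everywhere by the Lebesgue density theorem for $\mu$, so it is the translate of $\lambda_V$. It already gives mass $r^m$ to $B_r(a)$ for every $r$, hence it is all of $\mu$. Finally $0\in\supp\mu$ gives $aV=V$.
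\end{proof}

For a homogeneous subgroup $V$, let $f_j^V$ be the part of degree $j$ of the Taylor series of $F^{\lambda_V}$ at the origin. Every $x\in\G$ is uniquely of the form $x=vh$ with $v\in V$ and $h\in V^\perp$. This is a polynomial change of coordinates, with polynomial inverse, which commutes with dilations. Since $F^{\lambda_V}(vh)=F^{\lambda_V}(h)$, the polynomials $f_j^V$ depend only on $h$.

\begin{definition}\label{nondeg}
A polynomial norm is \emph{nondegenerate} if the following two conditions hold for some $J\in\N$.
\begin{itemize}
\item[(N1)] For every homogeneous subgroup $V\neq\{0\}$, the polynomials $f_1^V,\dots,f_J^V$ have no common zero in $V^\perp\otimes\C$ other than $0$.
\item[(N2)] A uniform measure is flat whenever its support coincides, near one of its points, with the common zero set of $J$ polynomials of degree at most $J$.
\end{itemize}
\end{definition}

\section{Almost every polynomial norm is nondegenerate}\label{S:generic}

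In this section we prove Theorem \ref{T:generic}. We fix $U$ and $\kappa$ as in that statement and put
$$J:=\kappa s(n+1)^2,\qquad D:=\kappa l .$$
Both conditions will be obtained from the following elementary form of transversality.

\begin{lemma}\label{sard}
Let $\mathcal O$ be open in a finite-dimensional vector space, let $\Xi$ be a manifold of dimension at most $M$, and let $\Psi\colon\mathcal O\times\Xi\to\R^K$ be smooth. The set of $P\in\mathcal O$ for which there is a $\xi$ with $\Psi(P,\xi)=0$ and $\operatorname{rank}\partial_P\Psi(P,\xi)>M$ is Lebesgue null.
\end{lemma}

\begin{proof}
Near such a pair, $M+1$ components of $\Psi$ have independent differentials. Their zero set is a manifold of dimension smaller than $\dim\mathcal O$, so its projection is null. Countably many such neighbourhoods suffice.
\end{proof}

\subsection{Complex zeros of the Gaussian transform}

\begin{proposition}\label{N1}
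If $D\geq J$, then (N1) holds for almost every positive $P\in\PP_D$.
\end{proposition}

\begin{proof}
Consider the pairs $(V,h)$, where $V\neq\{0\}$ is a graded subspace and $h$ is a unit vector of $V^\perp\otimes\C$. They form finitely many manifolds of dimension smaller than $(n+1)^2$. Write
$$\int_Ve^{-P((\delta_th)^{-1}v)}dv=\sum_{j\geq0}\Psi_j(P,V,h)\,t^j .$$
When $V$ is a subgroup, $\Psi_j$ is a positive multiple of $f_j^V(h)$. By homogeneity and Lemma \ref{sard}, it is enough to show that $\partial_P(\Psi_1,\dots,\Psi_J)$ has real rank at least $(n+1)^2$ everywhere.

Let $j$ be the least index with $h_j\neq0$. Choose a real linear form $\ell$ on $\g_j$ which vanishes on $V\cap\g_j$ and has $\ell(h_j)\neq0$. We regard $\ell$ as a function on $\g$. For $v\in V$ we have $\ell((\delta_th)^{-1}v)=-t^j\ell(h)$, because all brackets involving $h$ lie in higher layers. For $1\leq i\leq(n+1)^2$ put $q_i:=\ell^{\kappa i}U^{l-ij}\in\PP_D$. The derivative of the above integral with respect to $P$ in the direction $q_i$ is
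$$-t^{\kappa ij}\ell(h)^{\kappa i}\int_VU^{l-ij}e^{-P}dv+O(t^{\kappa ij+1}).$$
So the matrix $(\partial_{q_i}\Psi_{\kappa i'j})_{i,i'}$ is triangular with non-zero diagonal, and all the indices $\kappa i'j$ are at most $J$.
\end{proof}

\subsection{Variation of the measure of small balls}

Let $Y$ be an equiregular submanifold through the origin, with $d\geq1$, and keep the notation of Subsection \ref{SS:equi}. For a positive $P\in\PP_D$ and small $r$, define
\begin{equation}\label{Psi}
\Psi(P,r):=\int_{\{v\in V\,:\,P(v+\psi^r(v))\leq1\}}\varrho_P(\delta_rv)\,dv\ \sim\ 1+\sum_{k\geq1}\Psi_k(P)\,r^k .
\end{equation}
Here $v$ ranges in a fixed large ball of $V$. The function $\Psi$ is smooth up to $r=0$, since $P|_V$ has no critical points on $S:=V\cap\{P=1\}$. If $Y$ is an open piece of the support of a measure which is uniform for $P$, then Proposition \ref{regular} gives $\Psi(P,r)=1$ for small $r>0$. In that case $\Psi_k(P)=0$ for every $k\geq1$.

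The \emph{order of contact} of $Y$ at the origin is the least $p$ such that $\psi_p\neq0$. The rescaled manifold $\delta_{1/r}Y$ differs from the subgroup $V$ by $O(r^p)$ in $C^1$, and its tangent subgroup at $v+\psi^r(v)$ is the graph of $\beta(\delta_rv)$. Therefore
\begin{equation}\label{beta}
\beta(\delta_rv)=r^p\beta_p(v)+O(r^{p+1}),
\end{equation}
where $\beta_p$ is a homogeneous polynomial of degree $p$, possibly zero.

\begin{lemma}\label{contact}
If the order of contact of $y^{-1}Y$ is larger than $s$ for every $y\in Y$, then $Y$ is an open subset of a coset of a homogeneous subgroup.
\end{lemma}

\begin{proof}
The linear terms of $\psi$ occur among $\psi_1,\dots,\psi_{s-1}$, so $T_y=V_y$. The linear terms of $\beta$ have degree at most $s$, so they vanish by \eqref{beta}. Thus $y\mapsto V_y$ has zero differential, and $T_y$ is constant.
\end{proof}

Let $dS$ be the measure $\varrho_P(0)|\nabla(P|_V)|^{-1}\mathcal H^{d-1}_{eu}$ on $S$. For polynomials $A(w)$, $B(v,w)$ and $\zeta$, and for an even integer $k$, set
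\begin{equation}\label{Ik}
I_k(P,\zeta):=\int_S\Big(\int_{B_1(0)}B(v,w)^k\,d\lambda_V(v)-A(w)^k\Big)\zeta(w)\,dS(w).
\end{equation}
The objects $S$, $dS$, $B_1(0)$ and $\lambda_V$ all refer to $P$.

\begin{lemma}\label{variation}
Let $\ell$ be a linear form on $\g_j$ vanishing on $V\cap\g_j$. Put $A(w):=\ell(\psi_p(w))$ and $B(v,w):=\ell(\beta_p(v)w)$. If $k\geq2$ is even and $\zeta\in\PP_{D-kj}$, then the derivative of $\Psi$ with respect to $P$ in the direction $q:=\ell^k\zeta\in\PP_D$ is
$$\partial_q\Psi(P,r)=r^{kp}I_k(P,\zeta)+O(r^{kp+1}).$$
\end{lemma}

\begin{proof}
We have $q(w+\psi^r(w))=r^{kp}A(w)^k\zeta(w)+O(r^{kp+1})$. By the coarea formula, the variation of the domain in \eqref{Psi} contributes
$$-r^{kp}\int_SA^k\zeta\,dS+O(r^{kp+1}).$$
Similarly, $q(w+\beta(\delta_rv)w)=r^{kp}B(v,w)^k\zeta(w)+O(r^{kp+1})$. Differentiating the denominator in \eqref{rho} gives
$$\partial_q\log\varrho_P(\delta_rv)=r^{kp}\int_SB(v,w)^k\zeta(w)\,dS(w)+O(r^{kp+1}).$$
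At $r=0$ the measure $\varrho_P(\delta_rv)\,dv$ is $\lambda_V$, and the claim follows.
\end{proof}

The two terms in \eqref{Ik} come from the tangents and from the chords of $Y$, and they have opposite signs. We now show that they cannot cancel for all $k$.

A \emph{datum} consists of a graded subspace $V\neq\{0\}$, integers $1\leq j,p\leq s$, and a pair of polynomials $(A,B)$ of unit norm. We require that $A(w)$ be homogeneous of degree $j+p$ on $V$, and that $B(v,w)$ be homogeneous of degree $p$ in $v\in V$ and a linear function of the $j$-th layer of $w\in V$. The set of data is compact. Formula \eqref{Ik} makes sense for any datum, with $\lambda_V$ the normalised Lebesgue measure of $V$.

\begin{lemma}\label{nocancel}
For every $M$ there are $k_0$ and $l_0$ with the following property. If $l\geq l_0$, there is a neighbourhood $\mathcal O$ of $U^l$ in $\PP_D$ such that, for every $P\in\mathcal O$ and every datum, there are $M+1$ integers $k\in\kappa\N$, $0<k\leq k_0$, for which $I_k(P,\cdot)$ does not vanish identically on $\PP_{D-kj}$.
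\end{lemma}

\begin{proof}
Fix a datum, and let $S$, $B_1(0)$ and $\lambda_V$ refer to $U$. For $k\in\kappa\N$ put
$$E_k'(w):=\int_{B_1(0)}B(v,w)^kd\lambda_V(v),\qquad E_k''(w):=\tfrac12\big(A(w)^k+A(-w)^k\big).$$
These are even homogeneous polynomials on $V$, of degrees $kj$ and $k(j+p)$.

We claim that $E_k'-E_k''$ is not identically zero on $S$ for infinitely many $k$. Suppose otherwise, and fix $w\in S$. Consider the law of $|B(\cdot,w)|^\kappa$ under $\lambda_V\llcorner B_1(0)$, and the average of the Dirac masses at $|A(w)|^\kappa$ and $|A(-w)|^\kappa$. These two compactly supported measures have the same moments of all large orders, so they agree on $(0,\infty)$. The first has no atoms there, because $B(\cdot,w)$ is homogeneous of positive degree. The second is purely atomic. Hence both vanish on $(0,\infty)$, that is, $A(w)=0$ and $B(\cdot,w)=0$. As $w\in S$ was arbitrary, $(A,B)=0$, which is a contradiction.

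The non-vanishing of $E_k'-E_k''$ on $S$ is an open condition on the datum. So we can cover the set of data by finitely many compact sets, on each of which it holds for $M+1$ fixed values of $k$. Let $k_0$ be the largest of all these values.

Extend $E_k'$ and $E_k''$ to $\g$ by means of the orthogonal projection onto $V$. Put $\omega:=1$ if $V\subseteq\g_1$, and $\omega:=\sum_{i\geq2}|x_i|^{\kappa/i}$ otherwise. Define
$$\zeta:=\big(U^{kp/\kappa}E_k'-E_k''\big)\,\omega\,U^{l'},$$
with $l'$ chosen so that $\zeta$ has degree $D-kj$. This is possible when $l$ is larger than some $l_0$ depending only on $k_0$. We have $\zeta\in\PP_{D-kj}$. Indeed, in the first case $E_k'$ and $E_k''$ depend only on $x_1$, and in the second case $\omega$ vanishes to second order on $\g_1$.

Since $dS$ and $\zeta$ are even, $I_k(U^l,\zeta)$ is a positive multiple of $\int_S(E_k'-E_k'')^2\omega\,dS$. This integral is positive, because $\omega>0$ on a dense subset of $S$. Finally, $I_k(P,\zeta)$ is continuous in $P$ and in the datum. By compactness it stays positive for $P$ in a neighbourhood of $U^l$.
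\end{proof}

\subsection{Proof of Theorem \ref{T:generic}}

Let $M$ be the dimension of the space of $J$-tuples of polynomials of degree at most $J$. It does not depend on $l$. Let $k_0$, $l_0$ and $\mathcal O$ be given by Lemma \ref{nocancel}, with $l\geq l_0$ and $D\geq J$. In view of Proposition \ref{N1}, we only need to show that (N2) holds for almost every norm in $\mathcal O$.

The coefficients $\Psi_1,\dots,\Psi_{sk_0}$ in \eqref{Psi} depend only on $P$ and on the Euclidean $K$-jet of $Y$ at the origin, for some $K$ depending on $k_0$. Consider the $J$-tuples whose zero set is, near the origin, a $C^K$ submanifold through the origin. The $K$-jets of these submanifolds form a semialgebraic set of dimension at most $M$. Split it into finitely many manifolds $\Xi$ on each of which the dimensions of $T_0\cap(\g_1\oplus\dots\oplus\g_j)$ are constant. On $\Xi$, the space $V=T_0^0$ and the polynomials $\psi_k$, $k\geq1$, depend smoothly on the jet.

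The coefficients $a$ and $\beta$ are rational functions of the coordinates of the multivector \eqref{omega}. Hence \eqref{rho} and \eqref{Psi} make sense for any polynomial map $\psi=\sum_{k\geq1}\psi_k$. In this way $\Psi_1,\dots,\Psi_{sk_0}$ extend to smooth functions on $\mathcal O\times\Xi$.

Suppose now that (N2) fails for a norm $P\in\mathcal O$, because of a non-flat uniform measure $\mu$. The open piece of $\supp\mu$ in (N2) contains regular points. By Lemmas \ref{contact} and \ref{flatpiece}, at one of them the order of contact $p$ is at most $s$. Translate this point to the origin, which preserves the degree bound $J$. The resulting jet $\xi$ lies in one of the manifolds $\Xi$, and $\Psi_k(P,\xi)=0$ for $1\leq k\leq sk_0$.

Choose $\ell$ with $\ell\circ\psi_p\neq0$, and scale it so that the pair $(A,B)$ of Lemma \ref{variation} gives a datum. Lemmas \ref{variation} and \ref{nocancel} provide $M+1$ values of $k$ and directions $q_k\in\PP_D$ such that
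$$\partial_{q_k}\Psi_i(P,\xi)=0\quad\text{for }i<kp,\qquad\partial_{q_k}\Psi_{kp}(P,\xi)\neq0 .$$
So $\partial_P(\Psi_1,\dots,\Psi_{sk_0})$ has rank larger than $M$ at $(P,\xi)$. By Lemma \ref{sard}, such $P$ form a null set. \qed

\section{Uniform measures do not live on tilted subgroups}\label{S:tilted}

In this section $P$ is an arbitrary polynomial norm, and we prove Theorem \ref{T:tilted}. Its hypothesis reads $m(H_i^0)>m(H_i^\infty)=m$. The idea is to average the measure along the subgroups. This destroys the identity $F_r^\mu=c_m$, but only up to an error smaller than any power of $1/r$, and analyticity in $1/r$ restores it.

Suppose that the theorem fails, and take a counterexample in which $L$ is as small as possible. Put $X:=\supp\mu$ and $Y_i:=a_iH_i$.

\subsection{The support is a net in parallel cosets}

\begin{lemma}\label{net}
There is a constant $C_0$ such that, for every $i$, each point of $X\cup Y_i$ lies within distance $C_0$ of $X\cap Y_i$. Moreover, there is a connected subgroup $K$ such that $Y_i=Ka_i$ for all $i$.
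\end{lemma}

\begin{proof}
Suppose that $y_k\in X$ and $\dist(y_k,X\cap Y_i)\to\infty$. A limit of the measures $\mu^{y_k,1}$ is then supported on the limits of the other $L-1$ cosets $y_k^{-1}Y_{i'}$. Each of these limits is either empty or a coset of $H_{i'}$. This contradicts the minimality of $L$. So $X$ lies within bounded distance of $X\cap Y_i$.

Next suppose that $z_k\in Y_i$ and $R_k:=\dist(z_k,X)\to\infty$. By the first part, there are $y_k\in X\cap Y_i$ at distance $R_k+O(1)$ from $z_k$. A limit of the measures $\mu^{y_k,R_k}$ is supported in $H_i^\infty$, so by Lemma \ref{flatpiece} its support is all of $H_i^\infty$. However, it misses the open unit ball centred at a limit point of $\delta_{1/R_k}(y_k^{-1}z_k)$, and this point belongs to $H_i^\infty$. The contradiction proves the first assertion.

Write $Y_i=K_ia_i$ with $K_i:=a_iH_ia_i^{-1}$. The sets $Y_i$ are at bounded distance from one another, so $K_i\subseteq K_{i'}E$ for a compact set $E$. By means of a Malcev basis, the right cosets of $K_{i'}$ are the fibres of a polynomial map. This map is bounded on the vector space $K_i$, hence constant on it. Thus $K_i\subseteq K_{i'}$ for all $i$ and $i'$.
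\end{proof}

\begin{lemma}\label{rapid}
For every $b\in\N$ there is a constant $C_b$ such that
\begin{equation}\label{rapideq}
|F_r^\mu(x)-c_m|\leq C_b\,r^{-b}\qquad\text{for all }x\in Y_1\cup\dots\cup Y_L\text{ and }r\geq1 .
\end{equation}
\end{lemma}

\begin{proof}
Fix $i$ and $b$. There is an $R$ such that
\begin{equation}\label{norming}
\sup_{H_i\cap B_R(0)}|T|\leq2\sup_{E\cap B_R(0)}|T|
\end{equation}
for every polynomial $T$ of degree at most $b$ and every $C_0$-dense subset $E$ of $H_i$. Indeed, as $R\to\infty$ the spaces $\delta_{1/R}H_i$ converge to $H_i^\infty$, and the sets $\delta_{1/R}E$ become arbitrarily dense in them. On the unit balls of these spaces, the Lipschitz constant of a polynomial of degree at most $b$ is bounded by a fixed multiple of its supremum.

Let $x\in Y_i$ and $r\geq R$. Recall that $F_r^\mu(xh)=F^{\mu^{x,r}}(\delta_{1/r}h)$, and that the entire functions $F^{\mu^{x,r}}$ are locally uniformly bounded. So the Taylor polynomial $T$ of degree $b$ of $h\mapsto F^\mu_r(xh)-c_m$ approximates this function on $B_R(0)$ up to $O(r^{-b-1})$, uniformly in $x$. The function vanishes on $E:=x^{-1}X\cap H_i$, which is $C_0$-dense in $H_i$ by Lemma \ref{net}. Thus \eqref{norming} gives $T(0)=O(r^{-b-1})$. For $1\leq r\leq R$ it suffices to note that $F_r^\mu$ is bounded.
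\end{proof}

\subsection{Proof of Theorem \ref{T:tilted}}

Consider the Radon measures on $Y_1\cup\dots\cup Y_L$ which satisfy \eqref{growth} on open balls and \eqref{rapideq}, with the same constants. They form a non-empty, convex and weakly compact set. The group $K$ acts on this set by left translations. Being nilpotent, $K$ is amenable, so it fixes some element $\nu$. On each coset $Ka_i$ the measure $\nu$ is then a multiple of the Haar measure.

Fix $x\in Y_1$. Then $x^{-1}Kx=H_1$, and $x^{-1}Y_i=H_1b_i$ with $b_i:=x^{-1}a_i$. Put $W:=H_1^\infty$. The subspace $H_1$ is the graph of a linear map $\Lambda\colon W\to W^\perp$. The map $\Lambda_t:=\delta_t\Lambda\delta_{1/t}$ tends to $0$ as $t\to0$, so it is a polynomial in $t$ without constant term. Since $m(W)=m$, the change of variables $u=\delta_tw$ gives
\begin{equation}\label{entire}
F^\nu_{1/t}(x)=\sum_{i=1}^L\theta_i\int_W\exp\Big(-P\big((u+\Lambda_tu)\,\delta_tb_i\big)\Big)\,du
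\end{equation}
for some constants $\theta_i\geq0$.

The exponent is a homogeneous polynomial of degree $D$ in $(u,t)$, where $t$ has degree $1$. For bounded complex $t$ it therefore equals $-P(u)+O((1+\|u\|)^{D-1})$. Hence the right-hand side of \eqref{entire} is an entire function of $t$. By \eqref{rapideq} its Taylor series at $0$ is the constant $c_m$. We conclude that $F_r^\nu(x)=c_m$ for every $r>0$.

Now let $r\to0$. The cosets other than $Y_1$ are at positive distance from $x$, so their contribution to $F^\nu_r(x)$ tends to $0$. The contribution of $Y_1$ is $O(r^{m(H_1^0)-m})$, which also tends to $0$. This contradicts $c_m>0$. \qed

\section{Uniform measures which are almost flat at infinity are flat}\label{S:algebraic}

This section contains the proof of Theorem \ref{T:rigid}. We first find polynomial equations for the support. Then we describe the blowups of their zero sets at suitable points. Finally we use Theorem \ref{T:tilted} to show that the support fills an open piece of such a zero set.

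\subsection{Polynomial equations for the support}

\begin{lemma}\label{equations}
Let $\mu\in\U(m)$ and $j\in\N$. Let $T_R$ be the Taylor polynomial of degree $j$ of $F^{\mu^{0,R}}-c_m$ at the origin. Then $T_R$ is within $O(1/R)$ of a polynomial of degree at most $j$ which vanishes on $\supp\mu^{0,R}$. The implicit constant depends on $\mu$.
\end{lemma}

\begin{proof}
Choose finitely many points $x_i\in\supp\mu$ such that any polynomial of degree at most $j$ vanishing at all the $x_i$ vanishes on $\supp\mu$. Since $F^{\mu^{0,R}}(\delta_{1/R}x_i)=c_m$, we have $T_R(\delta_{1/R}x_i)=O(R^{-j-1})$. By linear algebra there is a polynomial $e_R$ of degree at most $j$, with coefficients $O(R^{-j-1})$, which agrees with $T_R\circ\delta_{1/R}$ at the $x_i$. Then $T_R-e_R\circ\delta_R$ vanishes on $\delta_{1/R}\supp\mu$, and $e_R\circ\delta_R=O(1/R)$.
\end{proof}

\subsection{Blowups of the zero sets}

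We use the following theorem on limits of semialgebraic sets \cite{Brocker,LS}. \emph{Given a semialgebraic family of subsets of $\R^n$ of dimension at most $d$, every limit of its members is semialgebraic of dimension at most $d$, and its number of connected components is bounded by a constant depending only on the family.} The references deal with compact sets, and the general case follows by stereographic projection.

By a \emph{ball} of $V\otimes\C$ we mean an open Euclidean ball centred at a point of $V$.

\begin{lemma}\label{logder}
Let $g_k$ be holomorphic functions on a ball of $V\otimes\C$, each satisfying a non-trivial polynomial equation in $(v,g_k)$ of degree bounded independently of $k$. After passing to a subsequence, there are a smaller ball and a constant $C$ such that $|\nabla g_k|\leq C|g_k|$ on that ball.
\end{lemma}

\begin{proof}
We may assume that $g_k\not\equiv0$ and that $\sum_ic_{i,k}(v)g_k^i=0$ with $c_{0,k}\not\equiv0$. After passing to a subsequence and omitting the zero coefficients, we can write $c_{i,k}=t_{i,k}(c_i+o(1))$, with $t_{i,k}>0$ and non-zero polynomials $c_i$. Take a smaller ball on whose closure no $c_i$ vanishes. There $g_k\neq0$ for large $k$.

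At each point of this ball, the largest term of the equation is comparable in modulus with another term. So $\log|g_k|$ stays within a bounded distance of the finite set of numbers $(\log t_{i,k}-\log t_{i',k})/(i'-i)$. As the ball is connected, the oscillation of $\log|g_k|$ on it is bounded uniformly in $k$. This function is harmonic, so its gradient is bounded on the ball of half the radius.
\end{proof}

\begin{proposition}\label{cosets}
Assume (N1). Let $V$ be a homogeneous subgroup with $\dim V=d\geq1$. For $1\leq j\leq J$, let $p_{j,k}$ be polynomials of degree at most $j$ which converge to $f_j^V$ as $k\to\infty$. Let $Z_k$ be the common zero set of $p_{1,k},\dots,p_{J,k}$. After passing to a subsequence, the following hold.
\begin{itemize}
\item[(i)] $\dim Z_k\leq d$.
\item[(ii)] There are $L\in\N$ and $x_\infty\in V$ with this property: if $x_k\to x_\infty$ and $\rho_k\to0$, then every limit of a subsequence of $\delta_{1/\rho_k}(x_k^{-1}Z_k)$ is contained in a union of at most $L$ left cosets of $d$-dimensional connected subgroups.
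\end{itemize}
\end{proposition}

\begin{proof}
We use the coordinates $x=vh$, and we denote by $h_a$ the scalar coordinates of $h\in V^\perp$. By (N1) and the Nullstellensatz, there is a $J_1\geq1$ such that the ideal generated by the $f_j^V$ contains all monomials in $h$ of degree at least $J_1$. Let $e(h)$ be the vector of the monomials in $h$ of degree smaller than $J_1$. One of its entries is $1$.

Every polynomial in $(v,h)$ of degree at most $J_1+s$ can be written as $\sum_jg_jf_j^V+c(v)\cdot e(h)$, where all summands have degree at most $J_1+s$. This is the surjectivity of a linear map between finite-dimensional spaces. It therefore persists when $f_j^V$ is replaced by $p_{j,k}$ with $k$ large. Applying it to the entries of $h_ae(h)$, we find square matrices $M_{a,k}(v)$, whose entries are polynomials of bounded degree, such that
$$h_ae(h)=M_{a,k}(v)e(h)\qquad\text{on }Z_k .$$
So on $Z_k$ the coordinate $h_a$ is a root of the characteristic polynomial of $M_{a,k}(v)$. In particular $Z_k$ has finite fibres over $V$, and (i) follows.

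Consider the square-free parts of these characteristic polynomials. Their discriminants are non-zero polynomials in $v$ of bounded degree. Normalise them and pass to a convergent subsequence. We find a ball $\Omega\subseteq V\otimes\C$ on which none of them vanishes for large $k$. On $\Omega$ the roots are distinct holomorphic functions, and on $\Omega\cap V$ each root is either real everywhere or real nowhere. Hence the part of $Z_k$ above $\Omega\cap V$ is contained in a bounded number of \emph{sheets}
$$Y_{i,k}=\{v\,\gamma_{i,k}(v):v\in\Omega\cap V\},$$
where the $\gamma_{i,k}$ are algebraic functions of bounded degree which are holomorphic on $\Omega$. All these sheets, with their translates and dilates, belong to one semialgebraic family.

Let $\tau_{i,k}(v)$ be the exterior product of the partial derivatives of $v\mapsto v\gamma_{i,k}(v)$, translated to the origin. Its coordinates $\tau^I_{i,k}$, in a basis adapted to the layers, are again algebraic of bounded degree and holomorphic on $\Omega$. We apply Lemma \ref{logder} to each of them. After shrinking $\Omega$, we get
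\begin{equation}\label{plucker}
|\tau^I_{i,k}(v)-\tau^I_{i,k}(\bar v)|\leq C|v-\bar v|\,|\tau^I_{i,k}(\bar v)|\qquad\text{for all }v,\bar v\in\Omega .
\end{equation}
Let $x_\infty$ be the centre of $\Omega$.

Take $x_k\to x_\infty$ and $\rho_k\to0$, and put $\tilde Y_{i,k}:=\delta_{1/\rho_k}(x_k^{-1}Y_{i,k})$. A dilation multiplies each coordinate $\tau^I$ by a constant, so it preserves \eqref{plucker}. Moreover, a bounded part of $\tilde Y_{i,k}$ comes from points with $v\to x_\infty$. Along a subsequence, therefore, the tangent spaces of $\tilde Y_{i,k}$, translated to the origin, converge uniformly on bounded sets to a single $d$-dimensional subspace $\mathfrak h_i$. We may also assume that $\tilde Y_{i,k}$ converges to a closed set $\tilde Y_i$.

For $\xi\in\mathfrak h_i$, project $\xi$ onto the tangent spaces of $\tilde Y_{i,k}$. The integral curves of the resulting vector fields converge to curves $t\mapsto y\exp(t\xi)$. Thus $\tilde Y_i$ is a union of left cosets of the subgroup $H_i$ generated by $\mathfrak h_i$. By the theorem quoted above, $\tilde Y_i$ is semialgebraic of dimension at most $d$. If it is not empty, it follows that $\dim H_i=d$ and that the cosets are the connected components of $\tilde Y_i$. Their number is bounded independently of $x_k$ and $\rho_k$, which proves (ii).
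\end{proof}

\subsection{Proof of Theorem \ref{T:rigid}}

Suppose that there are non-flat measures $\mu_k\in\U(m)$ having a tangent at infinity within distance $1/k$ of $\M(m)$. Replace $\mu_k$ by $\mu_k^{0,R_k}$, with $R_k$ large and suitably chosen, and pass to a subsequence. By Lemma \ref{equations} we may assume that $\mu_k\to\lambda_V$, and that $X_k:=\supp\mu_k$ is annihilated by polynomials of degree at most $j$ converging to $f_1^V+\dots+f_j^V$, for $1\leq j\leq J$. Taking differences, we obtain polynomials $p_{j,k}\to f_j^V$ as in Proposition \ref{cosets}, with $X_k\subseteq Z_k$. Let $d$, $L$ and $x_\infty$ be as in that proposition. Choose regular points $x_k\in X_k$ with $x_k\to x_\infty$.

We claim that $X_k$ has dimension $d$ at $x_k$ for some $k$. This is enough to conclude. Indeed $\dim Z_k\leq d$, and outside a subset of smaller dimension $Z_k$ is a $d$-dimensional manifold. So $X_k$ coincides with $Z_k$ near one of its points, and by (N2) the measure $\mu_k$ is flat, a contradiction.

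Suppose that the claim is false. Let $\Delta(\nu)$ be the distance of $\nu$ from the compact set of the measures $\lambda_W\in\M(m)$ with $\dim W=d$. Choose $\eta>0$ so small that:
\begin{itemize}
\item[(a)] $\Delta(\lambda_W)>\eta$ whenever $\lambda_W\in\M(m)$ and $\dim W\neq d$;
\item[(b)] if $\nu\in\U(m)$ and $\Delta(\nu)\leq\eta$, then $\supp\nu$ is not contained in a union of $L$ graded subspaces $W_i$ with $\dim W_i=d$ and $m(W_i)\neq m$.
\end{itemize}
Both are possible by compactness. For (b), a failure for all $\eta$ would give in the limit a $d$-dimensional subgroup $W$ with $m(W)=m$ inside such a union. Then $W$ would equal one of the $W_i$, which is absurd.

By Proposition \ref{regular} and (a), $\Delta(\mu_k^{x_k,r})>\eta$ when $r$ is small. On the other hand, $\mu_k^{x_k,r}\to\lambda_V$ as $k\to\infty$, uniformly for $r$ in compact subsets of $(0,1]$. Let $\rho_k$ be the largest $r\leq1$ with $\Delta(\mu_k^{x_k,r})\geq\eta$. Then $\rho_k>0$ and $\rho_k\to0$. A limit $\mu\in\U(m)$ of the measures $\mu_k^{x_k,\rho_k}$ satisfies
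\begin{equation}\label{critical}
\Delta(\mu)=\eta,\qquad\Delta(\mu^{0,R})\leq\eta\quad\text{for all }R\geq1 .
\end{equation}

By Proposition \ref{cosets}, $\mu$ is supported on at most $L$ cosets $a_iH_i$ with $\dim H_i=d$. We discard the cosets of zero $\mu$-measure. None of the remaining $H_i$ is a homogeneous subgroup with $m(H_i)=m$. Otherwise Lemma \ref{flatpiece} would give $\Delta(\mu)=0$.

Let $\nu=\lim_j\mu^{0,R_j}$ be a tangent at infinity of $\mu$. By \eqref{critical} and (b), there is a point $y\in\supp\nu$ which lies in none of the spaces $H_i^\infty$ with $m(H_i^\infty)\neq m$. Take $y_j\in\supp\mu$ with $\delta_{1/R_j}y_j\to y$. The distance of $y_j$ from the corresponding cosets $a_iH_i$ tends to infinity. Hence a limit of the measures $\mu^{y_j,1}$ is an $m$-uniform measure supported on finitely many cosets of non-homogeneous subgroups $H_i$ with $m(H_i^\infty)=m$. This contradicts Theorem \ref{T:tilted} and proves the claim. \qed

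\section{Conclusions}\label{S:end}

Let $U$ be the norm of Proposition \ref{stable} below. By Theorem \ref{T:generic}, for $l$ large we can choose a nondegenerate norm $P_0\in\PP_{\kappa l}$ such that all the elements of $\PP_{\kappa l}$ near $P_0$ are norms.

\begin{proof}[Proof of Theorem \ref{main}]
We use the norm $P_0$. Take a point $x$ at which Proposition \ref{tangents} holds, and normalise $\phi$ so that $\Theta^\alpha(\phi,x)=1$. Blow up any element of $\Tan_\alpha(\phi,x)$ at one of its regular points. By Proposition \ref{regular}, $\alpha$ is an integer $m$, and $\Tan_m(\phi,x)$ contains a flat measure $\lambda=\lim_k\phi^{x,r_k}$.

Let $\mathcal F$ be the distance from $\M(m)$, and let $\varepsilon$ be given by Theorem \ref{T:rigid}. Suppose that $\Tan_m(\phi,x)$ contains a non-flat measure. A tangent at infinity $\chi$ of that measure also belongs to $\Tan_m(\phi,x)$, and $\mathcal F(\chi)>\varepsilon$. Write $\chi=\lim_k\phi^{x,s_k}$ with $s_k<r_k$.

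The function $r\mapsto\mathcal F(\phi^{x,r})$ is continuous. So for large $k$ there is a $t_k\in(s_k,r_k)$ at which it equals $\varepsilon$, and such that it is at most $\varepsilon$ on $[t_k,r_k]$. Let $\xi\in\U(m)$ be a limit of the measures $\phi^{x,t_k}$. Then $\mathcal F(\xi)=\varepsilon$. We must have $r_k/t_k\to\infty$, since otherwise a dilate of $\xi$ would be the flat measure $\lambda$. Hence $\mathcal F(\xi^{0,R})\leq\varepsilon$ for all $R\geq1$. By Theorem \ref{T:rigid}, $\xi$ is flat. This contradicts $\mathcal F(\xi)=\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
A Haar measure of a homogeneous subgroup gives no mass to the spheres centred at the origin. So (ii) implies \eqref{density} for every homogeneous norm.

For the converse, fix $m$ and let $\mathrm{Gr}_m$ be the compact analytic manifold of the graded subspaces $V$ with $m(V)=m$. For a norm $P\in\PP_{\kappa l}$ consider the analytic function
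$$g_P(V):=\frac{\int_Ve^{-P}}{\int_Ve^{-P_0}}=\frac{|V\cap\{P\leq1\}|}{|V\cap\{P_0\leq1\}|},\qquad V\in\mathrm{Gr}_m .$$
These functions separate points. Indeed, if $V\neq W$ then $W\not\subseteq V$, so some linear form $\ell$ on some layer $\g_j$ vanishes on $V$ but not on $W$. For small $t>0$, the norm $P:=P_0+t\ell^\kappa U^{l-j}$ satisfies $g_P(W)<1=g_P(V)$.

The ring of analytic functions on a compact analytic manifold is Noetherian \cite{Frisch}. Apply this to the functions $g_P(V)-g_P(W)$ on $\mathrm{Gr}_m\times\mathrm{Gr}_m$. We find finitely many norms $P_1,\dots,P_N$ such that $g_{P_1},\dots,g_{P_N}$ separate the points of $\mathrm{Gr}_m$, for each of the finitely many values of $m$.

Suppose that $\phi$ has densities $\Theta_0,\dots,\Theta_N$ with respect to $P_0,\dots,P_N$. By Theorem \ref{main}, at almost every $x$ each tangent has the form $\Theta_0(x)\lambda_V$. Evaluating it on the unit ball of $P_i$ gives $g_{P_i}(V)=\Theta_i(x)/\Theta_0(x)$. These numbers determine $V$. So the tangent is unique, and the blowups converge to it.
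\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
By \cite[Theorem 3]{Merlo2}, a measure on a Carnot group with positive lower and finite upper $(Q-1)$-density, whose tangents are flat almost everywhere, is absolutely continuous with respect to $\mathcal H^{Q-1}$ and is carried by countably many $C^1_\G$-hypersurfaces. By \cite{AM2}, a measure with positive lower and finite upper $1$-density, whose tangents are flat almost everywhere, is $\mathcal P_1$-rectifiable. These hypotheses do not depend on the choice of the homogeneous distance, and Theorem \ref{main} provides them.
\end{proof}

\appendix

\section{An open set of polynomial norms}\label{appendix}

We follow the idea of Hebisch and Sikora \cite{HS} of making the bracket small by a linear change of coordinates. What we need in addition is that the triangle inequality survive a perturbation of the norm.

\begin{proposition}\label{stable}
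Let $\kappa:=4\,s!$. There is a polynomial norm $U\in\PP_\kappa$ such that, for every $l\geq1$, all the elements of $\PP_{\kappa l}$ sufficiently close to $U^l$ are polynomial norms.
\end{proposition}

\begin{proof}
Put $N_0(x):=(\sum_j|x_j|^{\kappa/j})^{1/\kappa}$ and $\Sigma:=\{N_0=1\}$. Let $N$ be a root of a positive element of some $\PP_D$, homogeneous of degree one. Given a graded group law on $\g$, define on $\Sigma\times\Sigma\times[0,1]$
$$\mathcal D(x,y,t):=\frac{tN(x)+(1-t)N(y)-N(\delta_tx\cdot\delta_{1-t}y)}{t(1-t)} .$$
The numerator vanishes at $t=0$ and $t=1$. So $\mathcal D$ is continuous, and it is smooth wherever $\delta_tx\cdot\delta_{1-t}y\neq0$. By homogeneity, $N$ satisfies the triangle inequality if $\mathcal D\geq0$.

Let $\mathcal Z:=\{x=y\in\Sigma\cap\g_1\}\times[0,1]$. At the points of $\g_1$ the differential of $N$ vanishes on the higher layers. Therefore $\mathcal D$ and its differential vanish on $\mathcal Z$, for every such $N$ and every group law. Consider the property
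\begin{equation}\label{strict}
\mathcal D>0\text{ outside }\mathcal Z,\text{ and the Hessian of $\mathcal D$ is positive definite transversally to }\mathcal Z .
\end{equation}
By Taylor's formula and compactness, \eqref{strict} persists under small perturbations of the group law and under small $C^3(\Sigma)$ perturbations of $N$ within the above class.

We first establish \eqref{strict} for the abelian law and for
$$N_c:=\Big(N_0^\kappa+c\sum_{j\geq2}|x_1|^{\kappa-2j}|x_j|^2\Big)^{1/\kappa},$$
with $c>0$ small. Let $\mathcal D_c$ be the corresponding function.

For $0<t<1$, Minkowski's inequality in $\ell^\kappa$ and the subadditivity of $|\cdot|^{1/j}$ give $\mathcal D_0\geq0$. Equality forces the vectors $(|x_j|^{1/j})_j$ and $(|y_j|^{1/j})_j$ to coincide. It also forces one of $x_j,y_j$ to vanish for each $j\geq2$, and $x_1,y_1$ to be positively proportional. So equality holds only on $\mathcal Z$. The same is true at the endpoints, because $\mathcal D_0(x,y,0)=1-|y_1|^{\kappa-2}\langle y_1,x_1\rangle$, and symmetrically at $t=1$. Near $\Sigma\cap\g_1$ we have $N_0=|x_1|+O(|x'|^4)$. Hence the quadratic part of $\mathcal D_0$ along $\mathcal Z$ is $\frac12|x_1-y_1|^2$.

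Near $\Sigma\cap\g_1$ we also have, uniformly for small $c$,
$$\frac{N_c-N_0}{c}=\frac1\kappa\sum_{j\geq2}|x_1|^{1-2j}|x_j|^2+O(|x'|^4).$$
Moreover, for $j\geq2$ the convexity of $|\cdot|^2$ gives
$$t|x_j|^2+(1-t)|y_j|^2-|t^jx_j+(1-t)^jy_j|^2\geq t(1-t)\big(|x_j|^2+|y_j|^2\big).$$
It follows that
$$\mathcal D_c\geq\mathcal D_0+\frac{c}{2\kappa}\big(|x'|^2+|y'|^2\big)$$
in a neighbourhood of $\mathcal Z$ which does not depend on $c$. Outside this neighbourhood, $\mathcal D_c>0$ for small $c$ by compactness. This proves \eqref{strict} for the abelian law.

Fix such a $c$. By persistence, \eqref{strict} holds for $N_c$ and the law defined by the bracket $\epsilon[\cdot,\cdot]$, provided $\epsilon>0$ is small. The map $\Lambda x:=(x_1,\epsilon x_2,\dots,\epsilon^{s-1}x_s)$ is a graded isomorphism from $(\g,[\cdot,\cdot])$ onto $(\g,\epsilon[\cdot,\cdot])$. So $U:=N_c^\kappa\circ\Lambda$ is a polynomial norm on $\G$. If $P\in\PP_{\kappa l}$ is close to $U^l$, then $(P\circ\Lambda^{-1})^{1/\kappa l}$ is close to $N_c$ in $C^3(\Sigma)$. It therefore satisfies \eqref{strict}, and $P$ is a norm.
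\end{proof}

\end{document}
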